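\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{THM}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\B}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sW}{\mathsf W}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Affine pavings for visible representations]{Affine pavings of nilpotent Hessenberg varieties for visible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Precup proved that the Hessenberg varieties of a nilpotent element which is regular in a Levi subalgebra are paved by affines. We remove the hypothesis on the element and determine how far the result extends beyond the adjoint representation. Let $V$ be an irreducible representation of a complex simple group. If $V$ has finitely many nilpotent orbits, then every Hessenberg variety of every nilpotent vector of $V$ is paved by affines. In rank at least four the converse holds: in every other irreducible representation, some nilpotent Hessenberg variety has odd cohomology. We also pave the nilpotent Hessenberg varieties of all cyclically graded semisimple Lie algebras.
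\end{abstract}
\maketitle

\section{Introduction and Results}

\noindent This paper determines the representations for which the paving theorem for nilpotent Hessenberg varieties is true. Let $G$ be a connected complex reductive group with Borel subgroup $B$, and let $V$ be a $G$-module. A vector $v\in V$ and a $B$-stable subspace $H\subseteq V$ define the \emph{Hessenberg variety}
\[
\B(v,H)=\{gB\in G/B: g^{-1}v\in H\}.
\]
Such varieties appear in the work of Goresky, Kottwitz and MacPherson on affine Springer fibers \cite{GKM}. The classical case is $V=\fg$ and $H\supseteq\mathfrak b$. We call $v$, and also $\B(v,H)$, \emph{nilpotent} if $0\in\overline{Gv}$. The module $V$ is \emph{visible} if it has finitely many nilpotent orbits.

For $V=\fg$, Precup \cite{P} paved $\B(N,H)$ by affines when $N$ is regular in a Levi subalgebra, extending work of Tymoczko \cite{T}. For $H$ inside the nilradical of $\mathfrak b$, Fresse \cite{F} treated all nilpotent elements in classical types, and Xue \cite{X} added $G_2$, $F_4$ and $E_6$. Both build on the work of De Concini, Lusztig and Procesi on Springer fibers \cite{DLP}, which De Concini and Maffei extended to $E_7$ \cite{DM}. In other representations, Hessenberg varieties of general vectors can have odd cohomology; see for example \cite{CVX}. We prove the following.

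\begin{THM}
Let $G$ be simple and let $V$ be an irreducible $G$-module.
\begin{enumerate}
\item If $V$ is visible, then $\B(v,H)$ is paved by affines for every nilpotent $v\in V$ and every $B$-stable subspace $H\subseteq V$.
\item If $V$ is not visible and $G$ has rank at least four, then some nilpotent Hessenberg variety of $V$ has nonzero odd rational cohomology, and so has no affine paving.
\end{enumerate}
\end{THM}

By \cite{Kac,KPV}, such a module $V$ is visible exactly when $\C[V]^G$ is a polynomial ring. In rank at least four the paving property therefore characterizes this condition too. Part (2) is false in rank one, since every closed subset of $\PP^1$ is paved. We leave part (2) open in ranks two and three.

Part (1) rests on Theorem \ref{graded}, which paves the nilpotent Hessenberg varieties of every cyclically graded semisimple Lie algebra. That theorem covers all symmetric pairs, and the adjoint representation in all types, including $E_8$. Unlike the cells of \cite{P}, ours need not be intersections with Schubert cells.

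Several tools are borrowed. The use of parabolic orbits, and of blow-ups relating neighboring Hessenberg varieties, comes from \cite{DLP}. Solving the equations one degree at a time follows \cite{GKM}. We allow an obstruction in degree one, an idea used for quiver Grassmannians in \cite{CEFR}. The reduction in Theorem \ref{graded} uses Vinberg's carrier algebra \cite{V}.

Section 2 collects facts about pavings, and Section 3 proves the reduction to fixed points. Sections 4 and 5 treat distinguished nilpotent elements. Section 6 proves both parts of the main theorem.

\section{Preliminaries}

\subsection{Pavings}
A variety is \emph{paved} if it has a finite filtration by closed subsets whose successive differences are affine spaces. The empty variety is paved. It suffices that the differences be paved. An \emph{$\A^k$-bundle} means an iterated torsor under vector bundles. For example, the complement $\Q$ of the diagonal in $\PP^1\times\PP^1$ is an $\A^1$-bundle over $\PP^1$.

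\begin{lem}\label{pave}
\begin{enumerate}
\item An $\A^k$-bundle over a paved base is paved. So is a bundle with paved fiber that is associated with a flag of vector bundles.
\item Let $Z\subset D\subset Y$ be smooth varieties, each a divisor in the next. In the blow-up of $Y$ along $Z$, the preimage of $D$ is the disjoint union of a closed copy $\tilde D$ of $D$ and an $\A^1$-bundle over $Z$.
\item In (2), suppose $Y$ is a line bundle over $S$, $D$ is its restriction to a divisor, and $Z$ is the zero section of $D$. Then the complement of $\tilde D$ is a line bundle over $S$, whose zero section is the strict transform of the old one. In particular, the blow-up of $\A^n$ along a linear subspace of codimension two is paved.
\item The blow-up of a smooth paved surface at a point is paved.
\end{enumerate}
\end{lem}
\begin{proof}
The bundles in (1) are trivial over each cell, by the Quillen--Suslin theorem. In (2), the strict transform $\tilde D$ meets the exceptional $\PP^1$-bundle in a section. In (3), if $z$ is a fiber coordinate and $g$ is a local equation of the divisor, the new fiber coordinate is $z/g$. In (4), the cell containing the point is replaced by $\PP^1$, by a closed $\A^1$ together with another $\A^1$, or by the blow-up of $\A^2$.
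\end{proof}

\subsection{Smoothness}
Write $\B=G/B$, and $H_x=gH$ for $x=gB$. Generic smoothness of $G\times_BH\to V$ gives the following.

\begin{lem}\label{smooth}
Fix $H$. For general $v$, and in particular for $v$ in an open orbit, $\B(v,H)$ is either empty or, as a scheme, smooth of codimension $\dim V/H$ in $\B$.
\end{lem}

\section{Fixed Point Reduction}

Fix a cocharacter $\lambda$ of $G$ and an integer $d$. Let $\fg_i\subseteq\fg$ be the weight space of weight $i$, and let $V_i\subseteq V$ be that of weight $d+i$. We take $d=0$ unless stated otherwise. Let $P=LU_P$ be the parabolic subgroup with Lie algebra $\fg_{\ge0}$. Each $P$-orbit $\cO\subseteq\B$ has a retraction $\rho:\cO\to\cO^\lambda$, and $\cO^\lambda$ is a copy of the flag variety $\B(L)$. The $P$-orbits, suitably ordered, are the differences of a closed filtration.

Let $v=v_0+v_1+\cdots$ with $v_i\in V_i$. For $x\in\cO^\lambda$, let $N_x\subseteq V_1^*$ be the annihilator of $\fg_1v_0+(H_x\cap V_1)$. Put
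\[
Y_0=\{x\in\cO^\lambda: v_0\in H_x\},\qquad Y=\{x\in Y_0: N_x\text{ annihilates }v_1\}.
\]
Thus $Y_0$ is a Hessenberg variety of the vector $v_0$ in the $L$-module $V_0$.

\begin{prop}\label{red}
Suppose $V_i\subseteq\fg_iv_0+H_x$ for all $i\ge2$ and $x\in Y_0$. Then $\rho$ maps $\B(v,H)\cap\cO$ onto $Y$. Over a subvariety $Z\subseteq Y$ on which $\dim N_x$ is constant, this map is locally trivial with fiber an affine space. It is trivial if $Z$ is an affine space.
\end{prop}
\begin{proof}
Fix $x_0\in\cO^\lambda$. Its stabilizer in $L$ is connected and solvable. So locally on $Z$, and globally if $Z$ is an affine space, there is a morphism $g:Z\to L$ with $x=g(x)x_0$.

Choose a maximal torus of $L$ fixing $x_0$. For $i\ge1$, let $\mathfrak n_i\subseteq\fg_i$ be the sum of the root spaces outside the stabilizer of $x_0$. The points of $\rho^{-1}(x)$ are uniquely written as $g(x)\exp(\eta)x_0$, with $\eta=\sum\eta_i$ and $\eta_i\in\mathfrak n_i$. Put $v'=g(x)^{-1}v$. The condition $\exp(-\eta)v'\in H_{x_0}$ says that $x\in Y_0$ and
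\[
\eta_iv_0'\equiv F_i(x,\eta_1,\dots,\eta_{i-1})\pmod{H_{x_0}\cap V_i}\qquad(i\ge1),
\]
where the $F_i$ are morphisms and $F_1=v_1'$.

The stabilizer of $x_0$ maps $v_0'$ into $H_{x_0}$, so $\mathfrak n_iv_0'\equiv\fg_iv_0'$ modulo $H_{x_0}$. For $i\ge2$ the left side is therefore a surjective linear function of $\eta_i$. For $i=1$ its cokernel is dual to $N_x$, and the equation is solvable exactly when $x\in Y$. Over $Z$ all ranks are constant, so the solutions form an $\A^k$-bundle.
\end{proof}

\begin{cor}\label{redcor}
\begin{enumerate}
\item Suppose $v=v_0$ and $\fg_iv=V_i$ for all $i\ge1$. If all Hessenberg varieties of $v$ for $(L,V_0)$ are paved, then so are all those for $(G,V)$.
\item If $L$ is a torus and the hypothesis of Proposition \ref{red} holds on every orbit, then $\B(v,H)$ is paved.
\end{enumerate}
\end{cor}

\section{The distinguished case}

Let $e$ be a distinguished nilpotent element of a simple Lie algebra $\fg$. Let $\fg=\bigoplus\fg(i)$ be its Dynkin grading, with associated parabolic subgroup $P=LU_P$. The orbit $Le$ is open in $\fg(2)$.

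\begin{thm}\label{dist}
Every Hessenberg variety $X\subseteq\B(L)$ of $e$ in the $L$-module $\fg(2)$ is paved.
\end{thm}

The proof occupies this section and the next. Suppose $X$ is defined by $U\subseteq\fg(2)$. Since $Ge\cap\fg(\ge2)=Pe$ and $Z_G(e)\subseteq P$, we have $X\cong\B(e,U\oplus\fg(>2))$. Fresse \cite[Theorem 1]{F} proves that for classical $\fg$, the variety $\B(e,\mathfrak i)$ is paved for every $B$-stable $\mathfrak i\subseteq\mathfrak b$. So we assume $\fg$ is exceptional, and read $L$ and $\fg(2)$ from the weighted Dynkin diagrams in \cite{CM}.

There is nothing to prove if $\dim\B(L)\le1$. For $F_4(a_2)$, $E_7(a_2)$ and $E_8(a_2)$ we have $\B(L)=\PP^1\times\PP^1$. A proper $X$ is then smooth and lies in a curve with one of its two degrees at most $1$, so its components are points or copies of $\PP^1$. The orbits $F_4(a_3)$ and $E_8(a_7)$ are treated in Section 5.

In the remaining cases $\fg(2)=(\sA\otimes\sB\otimes\sD)^*\oplus V'$, as in the table below, with $\dim\sD'=2$. We omit one-dimensional summands, which either impose no condition or make $X$ empty.
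\[
\begin{array}{l|c|l}
\text{orbit}&\dim\sA,\dim\sB,\dim\sD&V'\\ \hline
E_6(a_3),\ E_7(a_3),\ E_8(a_3)&2,2,2&\sB\oplus\sD\\
E_8(a_4)&2,2,2&\sB\oplus\operatorname{Hom}(\sD',\sD)\oplus\sD'\\
E_7(a_4),\ E_8(b_4)&2,2,3&\sB\oplus\sD\\
E_8(a_5)&2,2,3&\sB\oplus\operatorname{Hom}(\sD',\sD)\\
E_7(a_5),\ E_8(b_5)&2,3,3&\sD\\
E_8(a_6)&2,3,3&\operatorname{Hom}(\sD',\sD)\\
E_8(b_6)&2,3,4&\sD
\end{array}
\]
We apply Section 3 to this module and to the product of the general linear groups of these spaces. Let $\tau$ be the trilinear component of $e$. It imposes conditions $\tau(\sA_i,\sB_j,\sD_k)=0$ on the flags. We call the triples $ijk$ that occur \emph{boxes}; they form a lower set. Write $\ell=\sA_1$.

\subsection{Dimensions $(2,2,2)$}\label{222}
In coordinates, $\tau=a_1b_1d_1+a_2b_2d_2$. The single box $111$ defines a surface $\Sigma\subset(\PP^1)^3$. Each projection $\Sigma\to\PP^1\times\PP^1$ is the blow-up of two points. The fibers of $\Sigma\to\PP^1$ over noncoordinate points are smooth curves of bidegree $(1,1)$. Any other box confines two of the three flags to a finite set, and leaves disjoint coordinate lines or points.

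A condition from $\sB$ or $\sD$ fixes one flag at a general point. For $E_8(a_4)$, the flag in $\sD'$ is free, fixed, or identified with the flag in $\sD$. In every case $X$ is paved.

\subsection{Dimensions $(2,2,3)$}\label{223}
Here $\tau$ is multiplication of binary forms. In suitable bases indexed from $0$, we have $\tau(a_i,b_j,d_k)=\delta_{i+j,k}$, and the stabilizer of $\tau$ is $PGL_2$ modulo scalars. Give $a_i,b_j,d_k$ the weights $-i$, $1-j$, $k-1$.

Let $v_0=(\tau,b_1,d_1)$, or $v_0=(\tau,b_1,\iota)$ with $\iota$ the inclusion of $\sD'=\gen{d_0,d_2}$. Let $v_1=(0,b_0,0)$. The first and third components of $v_0$ reduce the connected stabilizer to the torus of $PGL_2$. Hence $v_0+v_1$ lies in the open orbit, and the orbit of $v_0$ has codimension one with normal direction $v_1$. Corollary \ref{redcor}(2) applies.

\subsection{Dimensions $(2,3,3)$}
Take $\sB=\sD=\C^3$, $\sA=\{a\in\C^3:\sum a_i=0\}$ and $\tau=\sum a_ib_id_i$. Put $u=e_1+e_2$, and
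\[
l_1=(0,-1,1),\qquad l_2=(-1,0,1),\qquad l_3=(1,-1,0).
\]
Unmentioned basis vectors have weight zero.

If $V'=\sD$, give $e_3\in\sB$ weight $-1$ and $e_3\in\sD$ weight $1$, and set
\[
v_0=(\tau,u),\quad v_1=(0,e_3),\quad
\xi=(l_1\otimes e_3\otimes e_1+l_2\otimes e_3\otimes e_2,\ e_3^*).
\]
Otherwise, reverse these two weights. Choose a basis $d_1',d_2'$ of $\sD'$ with weights $-1,0$, and record a map by its values on this basis. Set
\[
v_0=(\tau,(e_3,u)),\quad v_1=(0,(e_1,0)),\quad
\xi=(l_3\otimes u\otimes e_3,\ d_1'\otimes(e_1^*-e_2^*)).
\]

In both cases $v_0+v_1$ lies in the open orbit and $V_i=0$ for $i\ge2$. The space $\fg_1v_0$ is the hyperplane $\xi=0$ in $V_1$, and $\xi(v_1)\ne0$. So $Y=Y_0\setminus Z$, where $Z=\{x:\xi(H_x\cap V_1)=0\}$, and $N_x=0$ on $Y$. It suffices to pave $Y$.

We have $\cO^\lambda=(\PP^1)^3$, with points $(\ell,b,d)$ where $b,d\subset\gen{e_1,e_2}$. The variety $Y_0$ is defined by boxes as in \ref{222}, and possibly by $\ell=l_3$ and $d=u$. Assume $Z$ is nonempty and proper. In the first case, the tensor part of $\xi$ has rank two, so $Z$ is given by $d=\gamma(\ell)$ for an isomorphism $\gamma$. It satisfies $\gamma(l_1)=e_2$ and $\gamma(l_2)=e_1$. In the second case, $Z$ is given by some of the equations $\ell=l_3$, $b=u$, $d=u$.

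Thus a curve component of $Y_0$ lies in $Z$ or meets it at most once. If there are no boxes, then $Y$ is $\Q\times\PP^1$ or the complement of a subproduct in a product of lines. If $Y_0=\Sigma$, then $Y$ is a two-point blow-up of $\Q$, of $\A^1\times\PP^1$, or of $\PP^1\times\PP^1$ minus a point. All of these are paved.

\subsection{Dimensions $(2,3,4)$}
Again $\tau$ is multiplication of binary forms, now with $\sB=S^2\sA$ and $\sD=(S^3\sA)^*$. The second component $\kappa\in\sD$ imposes one condition $\kappa\in\sD_c$.

Use the bases and weights of \ref{223}, with $v_0=(\tau,d_1)$ and $v_2=(0,d_3)$. Then $v_0+v_2$ lies in the open orbit. The orbit of $v_0$ has codimension one, and its conormal line is spanned by
\[
\xi=(a_1\otimes b_2\otimes d_1-a_0\otimes b_2\otimes d_0+a_1\otimes b_1\otimes d_0,\ d_3^*)\in V_2^*.
\]
The tensor here has rank two in each slot. So $\xi$ can annihilate some $H_x$ only if $c\le3$ and $211,121,112$ are all boxes. By Corollary \ref{redcor}(2), we may assume this.

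Identify $\ell\in\PP(\sA)$ with the point $(\ell\sB)^\perp$ of the twisted cubic $\Gamma\subset\PP(\sD)$. The point $\kappa$ lies on no tangent of $\Gamma$ and on exactly one secant, whose ends we call $0$ and $\infty$.

Given $\ell$, a flag in $\sB$ amounts to a line $E=(\ell\sB_2)^\perp$ and a plane $\Pi=(\ell\sB_1)^\perp$ with $\ell\in E\subset\Pi$. The line $\sigma=(\sA\sB_1)^\perp$ joins the other two points of $\Pi\cap\Gamma$. Write the flag in $\sD$ as $p\in\Lambda\subset\Theta$. The three boxes above say
\[
p\in\sigma,\qquad p\in E,\qquad\Lambda\subset\Pi .
\]
If $X\neq\emptyset$, the only other possible boxes are $221$ and $113,122,131,212$. The last four give the \emph{optional conditions} $\Theta=\Pi$, $\Lambda=E$, $p=\ell$ and $\Lambda=\sigma$.

\smallskip
\emph{Case 1: $221$ is a box.} Then $p\in\Gamma$, $E=\gen{\ell,p}$ and $\sigma=\gen{p,n}$ with $n\in\Gamma$. Here a repeated point spans the tangent line. Also $c\ge2$.

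Suppose first that $\Lambda=\sigma$ is imposed. If $c=2$, then $\{p,n\}=\{0,\infty\}$, and $(\ell,\Theta)$ runs over $\PP^1\times\PP^1$, a copy of $\PP^1$, or a finite set. If $c=3$, then $(p,n,\Theta)$ runs over a two-point blow-up of $\Gamma\times\Gamma$, and $\ell$ is free. Each further optional condition determines $\ell$. Two of them leave a copy of $\Gamma$, and three leave a finite set.

Now suppose that $\Lambda=\sigma$ is not imposed. The pair $(\ell,p)$ runs over $\Gamma\times\Gamma$ or its diagonal, which we pave using $\Gamma=\A^1\sqcup\{\infty\}$. We have $\kappa\in E$ only at $(0,\infty)$ and $(\infty,0)$, and these points lie in one-dimensional cells. So over each cell the plane $\gen{E,\kappa}$ extends to a regular family of planes $\Xi$. Filter the preimage of the cell as follows:
\[
\begin{array}{ll}
\Pi=\Theta=\Xi:&\Lambda\text{ runs over }\PP^1;\\
\Pi\ne\Xi=\Theta:&\Lambda=E,\text{ and }\Pi\text{ runs over }\A^1;\\
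\Pi=\Xi\ne\Theta:&\Lambda=\gen{p,\kappa},\text{ and }\Theta\text{ runs over }\A^1;\\
\Pi,\Theta\ne\Xi\supset\Lambda:&\kappa\in E=\Lambda,\text{ and }(\Pi,\Theta)\text{ runs over }\A^2;\\
\Lambda\not\subset\Xi:&\Lambda\text{ runs over }\A^2\text{ and determines }\Pi,\Theta.
\end{array}
\]
Impose any of the conditions $\kappa\in\Lambda$, $\Lambda=E$ and $\Theta=\Pi$. Each nonempty piece is still an $\A^k$-bundle or a $\PP^1$-bundle, over the cell or over its point with $\kappa\in E$. So $X$ is paved.

\smallskip
\emph{Case 2: $221$ is not a box.} First consider a model family over $\A^1$, with $\Pi=\C^3$, $\sigma=\gen{e_1,e_2}$ and $\ell=e_1+ye_3$. Let $\mathcal M$ be the variety of $(y,p,E,\Lambda)$ satisfying the conditions that do not involve $\kappa$ or $\Theta$. The triples $(y,p,E)$ form a one-point blow-up of $\A^1\times\PP^1$. The optional conditions leave this surface, one of its two components over $y=0$, or their common point. The line $\Lambda$ is free or determined. Hence $\mathcal M$ and its fibers over $\A^1$ are paved.

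Map $X$ to $R=\{(\ell,\Pi)\}=\Gamma\times\PP^2$. For each $\ell$, the conditions $\ell\in\sigma$ and $\kappa\in\Pi$ define two distinct lines in $\PP^2$. Let $R_\kappa\subset R$ be the $\PP^1$-bundle over $\Gamma$ given by $\kappa\in\Pi$.

Over a cell of $\Gamma$, the set $R\setminus R_\kappa$ is an affine space on which $\ell\to\Pi/\sigma$ is given by a coordinate $y$. Trivialize $\sigma\subset\Pi$ and write $\ell=u_0+yu_1+ye_3$, where $u_0,u_1\in\sigma$ and $u_0$ is independent of $y$. Replace $e_3$ by $e_3+u_1$, and complete the nowhere vanishing section $u_0$ to a basis of $\sigma$. Here necessarily $\Theta=\gen{\Lambda,\kappa}$. So this part of $X$ is either empty or of the form $\A^k\times\mathcal M$.

Over $R_\kappa$, let $X_c$ be the closed part where $\Theta=\Pi$. Its complement is empty or is an $\A^1$-bundle over $X_{\min(c,2)}$. It remains to pave $X_1$, $X_2$ and $X_3$. The conditions $\ell\in\sigma$ and $\kappa\in\sigma$ define sections $s_1$ and $s_2$ of $R_\kappa\to\Gamma$. They meet transversally over $0$ and $\infty$, and nowhere else.

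Over $s_1$ and over its complement, $X_3$ is a bundle whose fiber is a fiber of $\mathcal M$. The variety $X_1$ is a $\PP^1$-bundle over $s_2$, a copy of $s_2$, or a finite set. For $X_2$, the optional conditions give:
\begin{itemize}
\item if $p=\ell$, a $\PP^1$-bundle over $s_1$ or over $s_1\cap s_2$, or a section of one;
\item if only $\Lambda=\sigma$, a two-point blow-up of $\{(\ell,p)\}=\PP^1\times\PP^1$;
\item if only $\Lambda=E$, the blow-up of $R_\kappa$ at $s_1\cap s_2$;
\item if only $\Lambda=E=\sigma$, two copies of $\PP^1$.
\end{itemize}

Finally, consider $X_2$ with no optional condition. Its fiber over $\ell=\infty$ is a two-point blow-up of a ruled surface. Over $\Gamma\setminus\{\infty\}$, with coordinate $t$, define $s_i$ by fiberwise linear forms $\varphi_i$ that agree at $t=0$. Then $\psi=(\varphi_2-\varphi_1)/t$ defines a section disjoint from $s_1$ and $s_2$. Over this section $X_2$ is a $\PP^1$-bundle.

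The complement of the section is $\A^2$, with coordinates $y_i=\varphi_i/\psi$. There $\ell,\kappa$ extend to a basis of $\Pi$ in which $\sigma$ has equation $y_1x_1+y_2x_2+x_3=0$. So this part of $X_2$ is the blow-up of $\A^2\times\PP^1$ along the disjoint lines $\{x_2=y_1=0\}$ and $\{x_1=y_2=0\}$. Apply Lemma \ref{pave}(2) to the divisor $x_2=0$, and Lemma \ref{pave}(3) to its complement.

\section{The orbit $E_8(a_7)$}

Here $\fg(2)=\sA^*\otimes\bigwedge^2\sW^*$, with $\dim\sA=4$ and $\dim\sW=5$. A box $(i;jk)$ is the condition $v(\sA_i)(\sW_j,\sW_k)=0$. The pairs $j<k$ occurring with a given $i$ form a lower set $R_i$, and $R_1\supseteq\dots\supseteq R_4$. We describe $R_i$ by listing its maximal elements. We reduce the problem to pencils of conics, in analogy with the parametrizations of quintic and quartic algebras in \cite{WY}.

\subsection{Reduction to conics}
Write $\sA=K\oplus\C a_0$ and $\sW=K\oplus J$, with $\dim K=3$. Give $K,J,a_0$ the weights $0,-1,2$. Let $v_0(a_0)$ be an area form on $J$, and for $a\in K$ let $v_0(a)$ be the form $\det(a,\cdot,\cdot)$ on $K$. Then
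\[
V_1=K^*\otimes K^*\otimes J^*,\qquad
\fg_1v_0=\textstyle\bigwedge^2K^*\otimes J^*,\qquad
\fg_iv_0=V_i\quad(i\ne1).
\]
Hence $v_0+v_1$ lies in the open orbit for general $v_1\in S^2K^*\otimes J^*$, and Proposition \ref{red} applies. The vector $v_1$ is a pencil of conics $C_\ell\subset\PP(K)$, $\ell\in\PP(J)$. It has four base points and three singular members.

An orbit $\cO$ is specified by the positions $i_1<i_2<i_3$ taken by $K$ in the flag of $\sA$, and the positions $k_1<k_2<k_3$ and $q_1<q_2$ taken by $K$ and $J$ in the flag of $\sW$. A point of $\cO^\lambda$ consists of $\ell$ and two flags in $\PP(K)$. These are $p'\in\Lambda'$, coming from $\sA$, and $p\in\Lambda$, coming from $\sW$.

If $Y_0\ne\emptyset$, no box forces $v_0(a_0)$ to vanish on $J$. Moreover $Y_0$ is defined by some of the conditions
\begin{equation}\label{zero}
p'\in\Lambda,\qquad\Lambda=\Lambda',\qquad p=p',
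\end{equation}
which come from the boxes $(i_1;k_1k_2)$, $(i_2;k_1k_2)$ and $(i_1;k_1k_3)$ respectively.

Let $t_{ab}\in\{0,1,2\}$ count the $r$ for which $(i_a;k_bq_r)$ is a box. It is weakly decreasing in $a$ and in $b$. Choose a basis of $K$ adapted to both flags. If basis vectors $y,z$ have indices $a,a'$ in the primed flag and $b,b'$ in the unprimed one, put $m(yz)=\min(t_{ab'},t_{a'b})$.

Then $N_x\subseteq S^2K\otimes J$ is the direct sum of the spaces $yz\otimes J_{m(yz)}$, where $J_0=0$, $J_1=\ell$ and $J_2=J$. So $\dim N_x=\sum m(yz)$. The equations of $Y$ say that $y$ and $z$ are conjugate for $C_\ell$ if $m(yz)=1$, and for the whole pencil if $m(yz)=2$. In particular, $m(yy)=1$ means $y\in C_\ell$, and $m(yy)=2$ means that $y$ is a base point.

The two flags have six relative positions:
\[
\begin{array}{lll}
\text{I: equal};&\text{II: }\Lambda=\Lambda',\ p\ne p';&\text{III: }p=p',\ \Lambda\ne\Lambda';\\
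\text{IV: }p\in\Lambda',\ p'\notin\Lambda;&\text{IV}'\text{: }p'\in\Lambda,\ p\notin\Lambda';&\text{V: general}.
\end{array}
\]
Denote the basis vectors other than $p,p'$ by $f\in\Lambda$, $f'\in\Lambda'$ and $r$. With $\wedge$ for minimum, the values of $m$ are as follows:
\[
\begin{array}{c|lllll}
\text{I}&pp:t_{11}&pf:t_{12}\wedge t_{21}&ff:t_{22}&pr:t_{13}\wedge t_{31}&fr:t_{23}\wedge t_{32}\\
\text{II}&pp:t_{21}&p'p':t_{12}&pp':t_{22}&pr:t_{23}\wedge t_{31}&p'r:t_{13}\wedge t_{32}\\
\text{III}&pp:t_{11}&pf:t_{12}\wedge t_{31}&ff:t_{32}&pf':t_{21}\wedge t_{13}&f'f':t_{23}\\
\text{IV}&pp:t_{21}&pf:t_{22}\wedge t_{31}&ff:t_{32}&p'p':t_{13}&pp':t_{23}\\
\text{V}&pp:t_{31}&p'p':t_{13}&ff:t_{22}&pf:t_{32}&fp':t_{23}
\end{array}
\]
Row IV$'$ is obtained by exchanging the flags and transposing $t$. The sixth entry of each row is $t_{33}$, which is zero if $Y\ne\emptyset$. An entry $m(yz)=2$ with $y\ne z$ would force a common tangent at a base point, so it makes the stratum empty. We use the numerals also for the corresponding strata of $Y$. On each of them $\dim N_x$ is constant.

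\subsection{The strata}
Let $S=\{(\ell,z):z\in C_\ell\}$, the blow-up of $\PP^2$ at the base points. Call a line \emph{tangent} at $z$ if it contains $z$ and is conjugate to $z$. At a smooth point this is the usual tangent $T_z$; at a node it is any line through the node. Points with a tangent line form the blow-up $\tilde S$ of $S$ at the three nodes.

Fix a base point $z_0$. Write each singular conic as $E\cup E^-$, with $z_0\in E$ and node $o$. The closed set $S_0=\{z\in T_{z_0}\}\subset S$ consists of the section $z=z_0$ and the three lines $E$. Projection from $z_0$ makes $S_1=S\setminus S_0$ an $\A^1$-bundle over $\PP(J)$.

Let $Z(d,d')$ be the variety of $(\ell,z,z')$ with $z\ne z'$, where $z$ is free, on $C_\ell$, or a base point for $d=0,1,2$, and likewise for $z'$. The smooth threefold $Z(1,1)$ contains a copy $\Q_\Lambda$ of $\Q$ for each line $\Lambda$ in a singular conic. It has a closed filtration with differences
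\[
\begin{array}{ll}
Z_1=\{z,z'\in S_0\},&\text{the three surfaces }\Q_E;\\
Z_2=\{z\in S_0,\ z'\in S_1\},&\text{an $\A^1$-bundle over }S_0;\\
Z_3=\{z\in S_1,\ z'\in T_z\},&\text{the three planes }\Q_{E^-}\setminus\{z=o\}\cong\A^2;\\
Z_4=\{z\in S_1,\ z'\notin T_z\},&\text{an $\A^1$-bundle over }S_1.
\end{array}
\]
So it is paved. The other $Z(d,d')$ are paved too. They are bundles with fiber $\PP^2$ minus a point, copies of $S\setminus\{z=z_0\}$, or copies of $\PP^1$.

Call $t$ \emph{triangular} if $t_{23}=t_{32}=0$ and the three \emph{corners} $t_{13},t_{22},t_{31}$ are positive.

\begin{lem}\label{strata}
Every stratum is paved, except possibly in the following cases with $t$ triangular: stratum $\mathrm V$ with at most one point required to be a base point, and strata $\mathrm{IV}$ and $\mathrm{IV}'$ with none.
\end{lem}
\begin{proof}
Suppose $t_{32}>0$, or that $t_{22}>0$ and the position is I or II. Then $C_\ell=\Lambda\cup\Lambda^-$, which leaves six choices of $(\ell,\Lambda)$. We must choose one point or two distinct points on $\Lambda$, each either free or confined to a finite set. In positions III and IV$'$ we then choose a line $\Lambda'\ne\Lambda$ through one of them, which is free or equal to $\Lambda^-$. In positions IV and V we choose a point off $\Lambda$, which is free, on $\Lambda^-$, or a base point. Each component is an $\A^k$-bundle over a point, $\PP^1$ or $\Q$. The case $t_{23}>0$ is symmetric. We now exclude these cases.

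Stratum I is a $\PP^1$-bundle over $\PP^1\times\PP^2$, over $S$, or over four lines; or it is $\tilde S$, or a disjoint union of lines. Stratum II is $Z(t_{21},t_{12})$. Stratum III is an $\A^1$-bundle over one of the varieties listed for I, unless both lines must be tangent. In that case $p$ is a node and we get copies of $\Q$.

Stratum IV is an $\A^1$-bundle over $Z(t_{21},t_{13})$ if $t_{22}\wedge t_{31}=0$. It is an $\A^2$-bundle over a variety listed for I if $t_{13}=0$. Otherwise $t$ is triangular, $\Lambda$ is tangent at $p$, and $p'\in C_\ell\setminus\Lambda$. If $p$ must be a base point, we get copies of $S_1$ or $\A^1$. If only $p'$ must be one, say $p'=z_0$, we get three closed affine lines on which $p$ is a node, with complement $S_1$. Stratum IV$'$ is symmetric.

Stratum V is an $\A^2$-bundle over some $Z(d,d')$ if a corner vanishes. If none vanishes and at least two equal $2$, its components are two-point blow-ups of $\A^2$, or copies of $\PP^1$.
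\end{proof}

For $F_4(a_3)$ we have $\fg(2)=S^2K^*\otimes J^*$, and the Hessenberg varieties are strata of type I. This settles that orbit.

\subsection{Merging strata}
Let $t$ be triangular. For the moment impose no base point conditions. Then
\begin{align*}
\tilde Z:=\mathrm{IV}'\cup\mathrm{II}&=\{(\ell,p,p',\Lambda'): p\ne p'\text{ on }C_\ell,\ \Lambda'\text{ tangent at }p'\},\\
\Omega:=\mathrm V\cup\mathrm{IV}'&=\{(\ell,p,p',f,\Lambda'): C_\ell\cap\Lambda'\supseteq p'+f,\ p\in C_\ell\setminus\Lambda'\}.
\end{align*}
Here $p'+f$ is a divisor on $\Lambda'$, and $\Lambda=\gen{p,f}$.

The threefold $\tilde Z$ is the blow-up of $Z(1,1)$ along the six curves $\{p'=o\}\subset\Q_\Lambda$. The lines $\Lambda'$ through $p'$ that miss $p$ form an $\A^1$-bundle over $Z(1,1)$. The fourfold $\Omega$ is its blow-up along the smooth locus $\Lambda'\subset C_\ell$. In particular, $\tilde Z$ and $\Omega$ are smooth.

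\begin{lem}\label{merge}
The following are paved:
\begin{enumerate}
\item $\tilde Z$, and more generally any iterated blow-up of $Z(1,1)$ along closed curves $\A^1$ that lie in strict transforms of the surfaces $\Q_\Lambda$ and avoid $p=o$;
\item $\Omega$, and its subvarieties $\{p'=z_0\}$ and $\{f=z_0\}$;
\item the blow-up $\tilde\Omega$ of $\Omega$ along the locus where $f=p'$ is a base point.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), use the pieces $Z_i$ with $(z,z')=(p,p')$. The centers lie over $Z_1\cup Z_3$, where Lemma \ref{pave}(2) applies repeatedly.

For (2) and (3), take $(z,z')=(p',p)$. We pave the preimage of each piece.

Over $Z_1$, the triples $(p',\Lambda',f)$ form a one-point blow-up of an $\A^1$-bundle over $E$. The choice of $p$ adds an $\A^1$-bundle. Over $Z_3$ we have an $\A^1$-bundle. The center of $\tilde\Omega$ misses both of these parts.

Over $Z_4$, the lines $\Lambda'$ form a line bundle with zero section $T_{p'}$. We obtain $\Omega$ by blowing up the zero section over the three divisors where $C_\ell$ is singular. We obtain $\tilde\Omega$ by then blowing up the new zero section $f=p'$ over the three divisors where $p'$ is a base point. All six divisors are copies of $\A^2$, so Lemma \ref{pave}(3) gives pavings.

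The same argument paves $\Omega$ over the closed part $\{p'=z_0\}\cong S_1$ of $Z_2$. There $\tilde\Omega$ adds an $\A^1$-bundle over $S_1$, by Lemma \ref{pave}(2).

On the rest of $Z_2$ we have $p'\in E\setminus z_0$ and $p\in E^-\setminus o$. The closed locus $f\in E^-$ is an $\A^1$-bundle over this plane. Its complement is given by $\Lambda'=E$ and $f\ne o$, and is $\A^3$ with coordinates $p,p',f$. In $\tilde\Omega$ it is replaced by its blow-up along a line.

This proves that $\Omega$ and $\tilde\Omega$ are paved. The subvariety $\{p'=z_0\}$ consists of three closed copies of $\A^2$ over $Z_1$, and a part over $Z_2$ that we have just paved. Finally, $\Omega$ is symmetric in $p'$ and $f$.
\end{proof}

Now restore the base point conditions. By \eqref{zero} and Lemma \ref{strata}, only two cases need attention.

Suppose $Y_0=\cO^\lambda$. If two corners equal $2$, then $t_{12}=t_{21}=2$ and all strata are paved. If exactly one does, we may assume by symmetry that it is $t_{13}$ or $t_{22}$. Then $\mathrm V\cup\mathrm{IV}'$ consists of four copies of $\{p'=z_0\}$ or of $\{f=z_0\}$. On it $\dim N_x=4$, and the other strata are paved.

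If all corners equal $1$ and $t_{12}=1$, then $\mathrm V\cup\mathrm{IV}'=\Omega$, with $\dim N_x=3$. In this case either $t_{21}=2$ and the other strata are paved, or $\mathrm{IV}\cup\mathrm{II}\cong\tilde Z$, with $\dim N_x=3$. The case $t_{21}=1$ is symmetric.

Suppose instead that $Y_0=\{p'\in\Lambda\}$. Stratum IV$'$ is paved unless $t_{12}=t_{31}=1$. If in addition $t_{21}=1$, then $\mathrm{IV}'\cup\mathrm{II}=\tilde Z$, with $\dim N_x=3$.

So Proposition \ref{red} paves $X\cap\cO$, unless $t$ is triangular with all corners equal to $1$ and one of the following holds:
\begin{enumerate}
\item[(E1)] $Y_0=\cO^\lambda$ and $t_{12}=t_{21}=2$;
\item[(E2)] $Y_0=\{p'\in\Lambda\}$, $t_{12}=1$ and $t_{21}=2$.
\end{enumerate}

\subsection{Merging orbits}
In (E1), $(i_1;q_2k_2)$ is a box and $(i_1;k_1k_2)$ is not, so $(q_1,q_2)=(1,2)$. In (E2), the triples $(i_1;q_1k_3)$, $(i_1;k_1k_2)$, $(i_2;k_1q_2)$ are boxes, while $(i_1;k_1k_3)$, $(i_1;q_2k_2)$, $(i_2;k_1k_2)$ are not. So $q_1<k_1<q_2<k_2$, that is, $(q_1,q_2)=(1,3)$. In both cases, reading off the boxes gives
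\[
R_1=\{15,24\},\quad R_2=\{14,23\},\quad
R_3=\{12\}\text{ or }\{13\},\quad R_4=\emptyset\text{ or }\{12\}.
\]
Case (E1) occurs only for $(R_3,R_4)=(\{13\},\emptyset)$. On an exceptional orbit $a_0\notin\sA_2$, and $a_0\notin\sA_3$ unless $R_3=R_4$.

For these four varieties we merge the exceptional orbits with neighboring ones. Each union used is the preimage of one $P$-orbit in a partial flag variety, so it can serve as one step of the filtration.

We use the following observation, as in \cite{DLP}. Suppose one step of a flag is a line in a rank two bundle, constrained only to lie in the kernel of a linear form. Forgetting that step is then the blow-up of the zero locus of the form, provided this locus is smooth of codimension two. Below, the proviso holds by Lemma \ref{smooth}.

\smallskip
\emph{The three cases with $(R_3,R_4)\ne(\{13\},\emptyset)$.} Omit $\sA_3$. Let $\mathcal W$ be defined by $R_1$, $R_2$ and the box $(4;12)$, inside the locus where $q_1=1$, $q_2\in\{3,4\}$ and $a_0\notin\sA_2$. Forget $\sW_3$ and drop the box $(2;23)$. This exhibits $\mathcal W$ as the blow-up of a threefold $\mathcal W^+$ along the locus where $(2;24)$ holds.

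On $\mathcal W^+$, insert $\sW_3=\sW_1+(\sW_4\cap K)$ and $\sA_3=\sA_2+\C a_0$. This identifies $\mathcal W^+$ with a piece of the kind studied above, with $(q_1,q_2)=(1,4)$. For it $Y_0=\{p'\in\Lambda\}$, and $t$ is triangular with $t_{11}$ its only entry equal to $2$. So $Y=\tilde Z$, and comparing dimensions gives $\mathcal W^+\cong\tilde Z$.

The center of the blow-up imposes $\Lambda=\Lambda'$ and $t_{21}=2$. It consists of the twelve affine lines in the surfaces $\Q_\Lambda$ on which $p$ is a base point. Thus $\mathcal W$ is paved, by Lemma \ref{merge}(1). Its locus $q_2=4$ is the union of the strict transforms of the $\Q_\Lambda$.

If $R_3=R_4=\{12\}$, the part of $X$ over $\mathcal W$ is a $\PP^1$-bundle. If $(R_3,R_4)=(\{12\},\emptyset)$, merge the two orbits with $q_1=1$, $q_2\in\{3,4\}$ and $a_0\notin\sA_3$. There $v(a_0)$ vanishes on $\sW_2$, so $(4;12)$ holds and we get an $\A^1$-bundle over $\mathcal W$.

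If $(R_3,R_4)=(\{13\},\{12\})$, the part of $X$ over $\mathcal W$ is the blow-up along the locus $(4;13)$. That box forces $q_2=4$ and $t_{32}=1$. By row II of the table, the center consists of the six curves $p'=o$. Lemma \ref{merge}(1) applies again.

\smallskip
\emph{The case $(R_3,R_4)=(\{13\},\emptyset)$.} Merge the two exceptional orbits. In their union, the closed locus $p\in\Lambda'$ of $X$ is paved by Lemma \ref{strata}, because $t_{21}=2$ on both.

On the complement, forget $\sW_2$ and drop the box $(1;24)$. This is the blow-up of a fourfold along the locus where $(1;34)$ holds. Insert $\sW_2=\sW_1+(\sW_3\cap K)$. The fourfold becomes the part $p\notin\Lambda'$ of a piece with $(q_1,q_2)=(1,3)$ and $Y_0=\cO^\lambda$. Its matrix $t$ is triangular, with $t_{11},t_{21}$ the only entries equal to $2$. Comparing dimensions, the fourfold is $\Omega$.

The center imposes $p'\in\Lambda$ and $t_{12}=2$, which says that $f=p'$ is a base point. So the complement is $\tilde\Omega$, and it is paved. This completes the proof of Theorem \ref{dist}. \qed

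\section{Arbitrary representations}

\subsection{Graded Lie algebras}

\begin{thm}\label{graded}
Let $\fg=\bigoplus_{k\in\Z/m}\fg^k$ be a graded semisimple Lie algebra, with $m\ge0$. Let $G^0$ be the connected group of automorphisms with Lie algebra $\fg^0$. Then every Hessenberg variety for $(G^0,\fg^1)$ of a nilpotent element $e\in\fg^1$ is paved.
\end{thm}
\begin{proof}
We may assume $e\neq0$. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fg^0$ and $f\in\fg^{-1}$. Write $\fg^k(i)$ for the eigenspaces of $h$. For $i\ge0$ we have $[\fg^0(i),e]=\fg^1(i+2)$. So Corollary \ref{redcor}(1), with $d=2$, reduces us to $(L,\fg^1(2))$, where $L$ is the centralizer of $h$ in $G^0$. Moreover $Le$ is open in $\fg^1(2)$.

Let $S$ be a maximal torus of the reductive group $Z_L(e)$. Applying the corollary to a general cocharacter of $S$ reduces us to $(Z_L(S),\fg^1(2)^S)$.

The subalgebra $\fs=\bigoplus_{k\in\Z}\fg^k(2k)^S$ is the fixed algebra of a diagonalizable group of automorphisms, so it is reductive. It contains the triple. The centralizer of the triple in $\fs$ is $\operatorname{Lie}S$, so $e$ is distinguished in $\fs$. Also $\fs(0)=\operatorname{Lie}Z_L(S)$ and $\fs(2)=\fg^1(2)^S$. Stable subspaces of $\fs(2)$ are sums of root spaces, so our varieties are products over the simple factors of $\fs$. Theorem \ref{dist} applies.
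\end{proof}

\begin{cor}
For every reductive $\fg$, every $x\in\fg$ and every $B$-stable $H\supseteq\mathfrak b$, the variety $\B(x,H)$ is paved.
\end{cor}
\begin{proof}
We follow the reduction in \cite[Section 5]{P}. Choose a cocharacter whose centralizer is the Levi subgroup $Z_G(x_s)$. Then $\operatorname{ad}x$ is invertible on $\fg_i$ for $i\ne0$, so Corollary \ref{redcor}(1) applies. In the Levi subalgebra $x_s$ is central and lies in every Hessenberg space, so $x$ may be replaced by $x_n$. Now use Theorem \ref{graded} with $m=1$.
\end{proof}

\subsection{Visible representations}
By \cite[Theorem 1]{Kac}, the nontrivial irreducible visible modules of simple groups are the following, up to automorphism. Where it applies, we indicate how $V$ arises as $\fg^1$, with $G$ acting as the derived group of $G^0$.
\begin{itemize}
\item $m=1$: the adjoint modules.
\item $m=0$: the standard modules of the classical groups; $S^2\C^n$ and $\bigwedge^2\C^n$ for $SL_n$; $S^3\C^2$; $\bigwedge^3\C^n$ for $n=6,7,8$; the (half-)spin modules of $Spin_n$ for $n=7,10,12,14$; $(Sp_6,\omega_3)$; $(E_6,27)$ and $(E_7,56)$.
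\item $m=2$: $(SO_n,S^2_0\C^n)$; $(Sp_{2n},\omega_2)$; $(Sp_8,\omega_4)$; $\bigwedge^4\C^8$; the (half-)spin modules for $n=9,16$; and $(F_4,26)$.
\item $m=3$: $S^3\C^3$, $\bigwedge^3\C^9$ and $(G_2,7)$.
\item The spin modules of $Spin_{11}$ and $Spin_{13}$.
\end{itemize}

\begin{proof}[Proof of part (1) of the main theorem]
Theorem \ref{graded} covers all but the last item. Let $n=6$ or $7$. Regard $Spin_{2n-1}$ as the stabilizer in $Spin_{2n}$ of a nonisotropic vector $y\in\C^{2n}$, and regard $V$ as a half-spin module. The flag variety of $Spin_{2n}$ consists of isotropic flags $F_1\subset\dots\subset F_{n-1}$. That of $Spin_{2n-1}$ is the subvariety where $y\in F_{n-1}^\perp$.

The weights of $V$ for $Spin_{2n-1}$ have multiplicity one, so $H$ is also stable under the larger torus. The short simple root vector is a sum of the last two simple root vectors of $Spin_{2n}$. These have different weights, so each preserves $H$. Thus $H$ is stable under a Borel subgroup of $Spin_{2n}$, and $\B(v,H)$ is a Hessenberg variety of $(v,y)\in V\oplus\C^{2n}$.

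This module is $\fg^1$ for a grading of $E_8$. In Bourbaki's numbering, for $n=6$ take the $\Z$-grading by the sum of the coefficients of $\alpha_1$ and $\alpha_8$. All of $\fg^1$ is then nilpotent. For $n=7$ take the coefficient of $\alpha_1$ modulo $3$. Then $V$ and $\C^{14}$ are the parts with coefficient $1$ and $-2$. The orbit closure of $(v,y)$ contains the nilpotent element $(0,y)$, so $(v,y)$ is nilpotent. Theorem \ref{graded} applies in both cases.
\end{proof}

\subsection{The converse}
Call a module \emph{odd} if one of its Hessenberg varieties, nilpotent or not, has nonzero odd rational cohomology. This property is preserved by automorphisms of the group.

\begin{lem}\label{levi}
Let $M\subset G$ be a Levi subgroup, and let $\mu$ be an extremal weight of the irreducible module $V$ that lies outside the span of the roots of $M$. Let $V'\subseteq V$ be the irreducible $M$-module with extremal weight $\mu$. If $V'$ is odd, then some nilpotent Hessenberg variety of $V$ has odd cohomology.
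\end{lem}
\begin{proof}
Choose a cocharacter $\lambda$ with centralizer $M$ and $d=\gen{\mu,\lambda}\ne0$, and choose $B$ so that $\lambda$ is dominant. Let $v\in V'$ and $H'\subseteq V'$ define a variety $X'$ with odd cohomology. Then $v$ is nilpotent in $V$, and $H=H'\oplus V_{>0}$ is $B$-stable, in the notation of Section 3. The variety $X'$ is open and closed in $\B(v,H)^\lambda$.

If $\B(v,H)$ had only even cohomology, so would its $\C^*$-equivariant cohomology. By the localization theorem, the fixed locus would have only even cohomology, a contradiction.
\end{proof}

\begin{lem}\label{odd}
The following irreducible modules are odd:
\begin{enumerate}
\item[(a)] highest weight $(a,b)$ for $SL_2\times SL_2$, with $a,b\ge2$;
\item[(b)] highest weight $a\omega_1+b\omega_2$ for $SL_3$, with $a+b\ge3$;
\item[(c)] highest weight $\omega_1+\omega_2$ for $SL_4$;
\item[(d)] $(\C^2)^{\otimes4}$ for $SL_2^4$, and $(\C^3)^{\otimes3}$ for $SL_3^3$;
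\item[(e)] $\C^4\otimes\bigwedge^2\C^5$ for $Sp_4\times SL_5$.
\end{enumerate}
\end{lem}
\begin{proof}
In each case a general vector will give a smooth curve with a component of positive genus, or a flag bundle over such a curve. It suffices to find a nonempty smooth curve with nef canonical class. We view vectors as sections, by the Borel--Weil theorem.

For (a), and for (b) with $ab=0$, take the zero curve in $\PP^1\times\PP^1$ or $\PP^2$. In the rest of (b) we may assume $a\ge2$ and $b\ge1$. Require a double zero along the fibers on which the line bundle has degree $a$. The bundle $V/H_x$ has graded pieces $\cO(a,b)$ and $\cO(a-2,b+1)$. The first is ample and the second is nef and nontrivial, so the curve is nonempty. Its canonical class is $\cO(2a-4,2b-1)$.

For (c), vectors are sections of $\mathfrak{sl}(\Pi)\otimes\cO(1)$ on the space $\PP^3$ of hyperplanes $\Pi\subset\C^4$. Require the value to be strictly upper triangular for the flag in $\Pi$. These five conditions on the six-dimensional flag variety have a solution, because the quadratic and cubic invariants have a common zero on $\PP^3$. The root contributions cancel the relative canonical class, leaving $\cO(5-4)=\cO(1)$.

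For (d), regard a section of $\cO(1,1,1,1)$ as a $2\times2$ matrix depending on $(x_1,x_2)$. Require $x_3$ and $x_4$ to be its left and right kernels. We get the smooth determinant curve of bidegree $(2,2)$. For $SL_3^3$, the equations $v(x_1,x_2,\cdot)=0$ define a curve of genus one in $\PP^2\times\PP^2$.

For (e), use the notation of Section 5, with $\sA$ symplectic and its flags self-dual. The flag variety has dimension $14$. Impose the thirteen boxes $(i;jk)$ with $i+j+k\le7$. In standard coordinates their weights sum to $(5,2;\,10,7,5,3,1)$. The anticanonical weight is $(4,2;\,8,6,4,2,0)$, so the difference is dominant. It remains to prove that the curve is nonempty.

Let $v_0\in H$ have coordinates $v_0(a_i)(w_j,w_k)=\delta_{i+j+k,8}$ for $j<k$. Vary the bases by $w_j\mapsto w_j+\sum_{k>j}x_{jk}w_k$ and $a_i\mapsto a_i+\sum_{k>i}y_{ik}a_k$. The symplectic condition is $y_{34}=-y_{12}$ and $y_{24}=y_{13}$. The linear terms of the thirteen equations are
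\begin{gather*}
x_{12}+y_{12},\quad x_{23}+x_{45}+y_{12},\quad x_{12}+x_{45}+y_{23},\\
x_{34}+y_{23},\quad x_{12}+x_{34}+y_{34},\quad x_{23};\\
x_{13}+y_{13},\quad x_{35}-x_{24}+y_{13},\quad x_{35}+y_{24},\quad x_{24}-x_{13};\\
y_{14}-x_{14},\quad x_{25}-x_{14};\qquad -x_{15}.
\end{gather*}
The first six vanish only if $y_{34}=3y_{12}$, and the next four only if $y_{24}=2y_{13}$. Under the symplectic condition, all the variables in these two groups then vanish. So the thirteen forms are independent, and $G\times_BH\to V$ is dominant. Being proper, it is surjective.
\end{proof}

\begin{proof}[Proof of part (2) of the main theorem]
Let $\mu$ be the highest weight of a module that is not in the list above. We find a Levi subgroup to which Lemmas \ref{levi} and \ref{odd} apply.

\smallskip
\emph{Simply laced types.} Normalize the roots to have squared length $2$. Let $\theta$ be the highest root and put $h=(\mu,\theta)$. The roots $\beta$ with $(\beta,\theta)=1$ generate the root lattice.

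If $\mu=a\theta$ with $a\ge2$, two orthogonal such roots give (a), and $\theta$ is outside their span. If $h\ge3$ and $\mu$ is not a multiple of $\theta$, choose $\beta$ with $\mu\notin\gen{\beta,\theta}$. This gives (b).

Suppose $h=2$ and $\mu=2\omega$ for a weight $\omega$, which is then minuscule. We may assume that $\omega$ does not give the standard module of $SL_n$ or $SO_{2n}$, up to automorphism. Then $(\omega,\omega)>1$, and there are two orthogonal roots pairing to $1$ with $\omega$. They give (a). The projection of $\omega$ to their span has squared length $1$, so $\mu$ is outside this span.

Suppose $h=2$ and $\mu$ is not twice a weight. Then $\theta=\beta_1+\beta_2$ for roots with $(\mu,\beta_i)=1$, and $\mu-\theta$ is orthogonal to both. Since $\mu\ne\theta$, some root $\beta$ with $(\beta,\theta)=1$ is not orthogonal to $\mu-\theta$. Together these roots span a subsystem $A_3$, with simple roots $\beta_1,\beta_2,\beta_3$ and $(\mu,\beta_3)\ne(\theta,\beta_3)=-1$.

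All pairings of $\mu$ with roots lie in $[-2,2]$, so $(\mu,\beta_3)$ is $0$ or $-2$. This gives (c) or its dual. Some root outside this $A_3$ projects to a minuscule weight of it, and such a weight pairs nonintegrally with $\omega_1+\omega_2$. Hence $\mu$ is outside the span of $A_3$.

If $h=1$, the modules to consider are $\bigwedge^k\C^n$ with $4\le k\le n/2$ and $n\ge9$; $\bigwedge^3\C^n$ with $n\ge10$; and the half-spin modules of $D_n$ with $n\ge9$. Four disjoint pairs or three disjoint triples of coordinates give (d). An unused coordinate shows that the weight is outside the span.

\smallskip
\emph{Types $B_n$ and $C_n$.} Write $\mu=(\mu_1\ge\dots\ge\mu_n\ge0)$. We use Levi factors of type $A$ on blocks of coordinates of a signed permutation of $\mu$. The span condition holds if a block has nonzero sum or an unused coordinate is nonzero.

If $\mu_1+\mu_2\ge3$, the block $(\mu_1,\mu_3,-\mu_2)$ gives (b), unless $\mu=(a,a,0,\dots,0)$. In that case two blocks $(a,0)$ give (a). The remaining weights outside the list are handled as follows:
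\[
\begin{array}{l|l|c}
\mu&\text{Levi factor}&\text{case}\\ \hline
(1^k,0^{n-k}),\ 3\le k<n&(1,1,0,-1)&\text{(c)}\\
(1^n),\ n\ge5&(1,-1),\ (1,-1)&\text{(a)}\\
(1^4)\text{ in }B_4&(1,-1)\text{ and }B_1&\text{(a)}\\[2pt]
(\frac32,\frac12,\dots,\frac12)&(\frac32,\frac12,-\frac12,-\frac12)&\text{(c)}\\[2pt]
(\frac12,\dots,\frac12),\ n\ge7&(\frac12,\frac12,-\frac12,-\frac12,-\frac12)\text{ and }B_2&\text{(e)}
\end{array}
\]

\emph{Type $F_4$.} Let $\varepsilon_1$ be the highest short root. Outside the list we have $\gen{\mu,\varepsilon_1^\vee}\ge3$. If $\mu$ is not a multiple of $\varepsilon_1$, some short subsystem $A_2$ containing $\varepsilon_1$ has $\mu$ outside its span, and gives (b). If $\mu=a\varepsilon_1$ with $a\ge2$, the roots $(1,1,0,0)$ and $\frac12(1,-1,1,1)$ give (a).
\end{proof}

\end{document}
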